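\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{result}{Result}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\Mg}{\overline{\mathcal M}_g}
\newcommand{\ddb}{i\partial\bar\partial}

\title{Pairings in TQFT and the volume conjecture}
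\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each pants decomposition of a surface $\Sigma$ gives a basis of the $\mathrm{SO}_3$ TQFT space of level $r$. We show that at the root $q=e^{2\pi i/r}$ the largest pairing between two such bases grows like $\exp(rV/4\pi)$, where $V$ is the hyperbolic volume of $\Sigma\times[0,1]$ with cusps along the two decompositions. Their relative position is arbitrary. The surface is either a punctured sphere, or closed of any genus with non-separating pants curves. This proves the Chen--Yang volume conjecture for the complement of these curves in $\Sigma\times S^1$. We also prove Belletti's maximum volume conjecture for all trivalent polyhedral graphs. The upper bound comes from an exact recursion between the levels $r$ and $r+2$. The lower bound comes from the maximum principle on Teichm\"uller space, applied to the conformal blocks of the $(2,r)$ minimal model.
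\end{abstract}

\tableofcontents

\section{Introduction and main results of the paper}

The topological quantum field theory (TQFT) predicted by Witten and built by Reshetikhin and Turaev \cite{rt} assigns a vector space to a surface, and a basis of this space to each pants decomposition. In the skein model \cite{bhmv} these objects are combinatorial. A basic problem is to find geometry in the pairings between two bases when the level $r$ is large.

At the unitary root of unity this is a question of semi-classical analysis. March\'e and Paul \cite{mp} treated the punctured torus and the four times punctured sphere by means of Toeplitz operators, and Detcherry \cite{det} obtained pairing formulas in higher genus. The pairings oscillate, and the simplest one, the $6j$-symbol, is governed by a spherical tetrahedron.

At the root $q=e^{2\pi i/r}$, with $r$ odd, the Hermitian form is indefinite and hyperbolic geometry is expected. Chen and Yang \cite{cy} conjectured that the Turaev--Viro invariants of a hyperbolic 3-manifold satisfy
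\[
\lim_{r\to\infty}\frac{2\pi}{r}\log TV_r(M)=\Vol(M).
\]
The growth of a single $6j$-symbol is known \cite{cos,bdky}. It gives the conjecture for fundamental shadow links \cite{bdky}, whose complements are made of regular ideal octahedra. Other known cases include the figure-eight knot and surgeries on it \cite{dky,oht}, certain Dehn fillings of fundamental shadow links \cite{shen,mwyy}, and manifolds with a one-edge triangulation \cite{mwy}. These results rest on the analysis of an explicit sum. For two arbitrary pants decompositions, the pairing is a sum of products of arbitrarily many $6j$-symbols, with exponentially large cancellations. We determine its growth without evaluating this sum.

\subsection{Main results}

Let $P$ and $P'$ be pants decompositions of a surface $\Sigma$. Throughout this subsection we assume one of the following:
\begin{itemize}
\item[(a)] $\Sigma$ is closed of genus $g\ge2$, and no curve of $P$ or $P'$ is separating;
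\item[(b)] $\Sigma$ is a sphere with at least four punctures.
\end{itemize}
Let $(\vp^P_a)$ and $(\vp^{P'}_b)$ be the two normalized bases, and put
\[
K_r(P,P')=\max|\la\vp^P_a,\vp^{P'}_b\ra|,
\]
where the maximum is over all colorings, including those of the punctures. If $P$ and $P'$ have no common curve, the complement of $P\times\{0\}\cup P'\times\{1\}$ in $\Sigma\times[0,1]$ is hyperbolic with geodesic boundary. We write $V(P,P')$ for its volume. The case of common curves is defined in Subsection \ref{volumes}. All limits are taken over odd $r$.

\begin{result}[see Theorem \ref{main} and Corollary \ref{planar}]\label{r1}
\[
\lim_{r\to\infty}\frac{4\pi}{r}\log K_r(P,P')=V(P,P').
\]
\end{result}

For two curves meeting twice on the four times punctured sphere, $V$ is the volume of two regular ideal octahedra, and we recover the growth rate of the $6j$-symbol found in \cite{bdky}. For $\Sigma$ closed and $f$ pseudo-Anosov, $V(P,f^mP)/m$ tends to the volume of the mapping torus of $f$, by Proposition \ref{vrv} and \cite{km}.

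Let $M(P,P')$ be the complement of $P\times\{0\}\cup P'\times\{\frac12\}$ in $\Sigma\times\R/\Z$. It is hyperbolic when $P$ and $P'$ have no common curve, and in case (b) it is a link complement in $S^3$. We write $\Vol(M)=v_3\|M\|$, where $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. For hyperbolic $M$ this is the usual volume.

\begin{result}[see Corollary \ref{planar}]\label{r2}
All the manifolds $M(P,P')$ satisfy the volume conjecture:
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log TV_r(M(P,P'))=\Vol(M(P,P')).
\]
\end{result}

Next let $\Gamma$ be a 3-connected planar trivalent graph. Let $\la\Gamma,c\ra_r$ be the Kauffman bracket of $\Gamma$ colored by $c$, divided at each vertex by the square root of the corresponding theta graph. Let $\overline\Gamma$ be the rectification of $\Gamma$, that is, the right-angled ideal polyhedron whose 1-skeleton is the medial graph of $\Gamma$.

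\begin{result}[see Theorem \ref{poly}]\label{r3}
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log\max_c|\la\Gamma,c\ra_r|=\Vol(\overline\Gamma).
\]
\end{result}

This is the trivalent case of Belletti's maximum volume conjecture \cite{bel1,bel2}, a companion of the volume conjecture for polyhedra \cite{cgv}. Belletti proved it for graphs obtained from the tetrahedron by blowing up trivalent vertices and subdividing triangular faces. Their rectifications are unions of regular octahedra.

The proofs rest on two further statements. The first is an upper bound. A bound of this kind with a large multiplicative constant is due to Detcherry and Kalfagianni \cite{dk}, but our argument needs the exact constant.

\begin{result}[see Theorem \ref{upper}]\label{r4}
Let $f$ be a mapping class of a surface of genus at least $2$ with at least one puncture, and let $M_f$ be its mapping torus. The spectral radius of $f$ in the TQFT is at most $\exp\big(\frac r{4\pi}(\Vol(M_f)+o(1))\big)$.
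\end{result}

The second replaces the WKB quasi-modes of \cite{mp}. For $\Sigma$ closed, the vacuum of the $(2,r)$ Virasoro minimal model gives a vector $k_r(Y)$ of the TQFT space for each point $Y$ of Teichm\"uller space. Let $V_R$ be the renormalized volume of quasi-Fuchsian manifolds, extended to nodal surfaces.

\begin{result}[see Theorem \ref{main}]\label{r5}
After multiplying each $k_r$ by a suitable constant, one has in $L^1_{\rm loc}$, for every $P$ without separating curves,
\[
\frac{4\pi}r\log\max_a|\la k_r(Y),\vp^P_a\ra|\longrightarrow V_R(P,Y).
\]
\end{result}

Here is the mechanism. In the limit, the difference of the two sides is plurisubharmonic. By Result \ref{r4}, its value at the nodal surface $fP$ is at most its value at $P$, for every mapping class $f$. It follows that the value at $P$ is a global maximum. But $P$ becomes an interior point once we divide by the Dehn twists along it, so the difference is constant.

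The relation between Virasoro blocks of large central charge and hyperbolic volume is familiar in physics, see \cite{cez}. The use of a holomorphic subbundle to bound a monodromy from below is borrowed from \cite{ekmz}. Our recursion in the level was suggested by the Heisenberg bimodules of noncommutative tori \cite{rie} and by the blow-up equations as presented in \cite{bfl}.

We do not treat separating curves on closed surfaces, and we do not identify the colorings which realize the maximum. We expect the following.

\begin{conjecture}
For any $P,P'$ and any admissible colorings $a_r,b_r$ whose colors are all $r/2+o(r)$ and which agree on common curves, $\frac{4\pi}r\log|\la\vp^P_{a_r},\vp^{P'}_{b_r}\ra|$ tends to $V(P,P')$.
\end{conjecture}

\subsection{Organization of the paper}

Section \ref{tqft} expresses the pairings as traces of monodromies of fibered manifolds. Section \ref{level} establishes the recursion in the level, using a lemma proved in the appendix. Section \ref{growth} deduces Result \ref{r4} from it. Section \ref{pairings} contains the lower bound and the applications. It uses Sections \ref{level} and \ref{growth} only through Corollary \ref{upperK}.

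\section{Pairings in TQFT}\label{tqft}

\subsection{Basics of TQFT}

Let $r\ge5$ be odd. We set
\[
A=e^{i\pi/r},\qquad q=A^2,\qquad \hbar=2/r,\qquad \zeta^w=e^{2\pi i\hbar w}\quad(w\in\C).
\]
Thus $\zeta=q^2$ has order $r$. Colors are shifted by one as in \cite{mp}, and run over $\{1,3,\dots,r-2\}$.

Let $\Sigma$ be an oriented surface with punctures colored by $c$. The space $V_r(\Sigma,c)$ of \cite{bhmv} has dimension bounded by a power of $r$ and carries a non-degenerate Hermitian form. A mapping class $f$ preserving $c$ acts by an isometry $\rho_r(f)$, defined up to a phase. A pants decomposition $P$ gives an orthogonal basis $(\vp^P_a)$ indexed by admissible colorings, normalized by $\la\vp_a^P,\vp_a^P\ra=\pm1$. This basis diagonalizes the Dehn twists along $P$. Put $\|x\|_P=\max_a|\la x,\vp^P_a\ra|$. Then
\begin{equation}\label{compare}
\|x\|_P\le\dim V_r\cdot K_r(P,P')\,\|x\|_{P'},\qquad K_r(P,P')\le e^{Cr},
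\end{equation}
with $C$ depending on $P,P'$. The second bound holds because the entries of an elementary change of basis are sums of at most $r$ ratios of quantum factorials.

A simple closed curve $\gamma$ acts by the curve operator $T^\gamma_r$, with eigenvalue $-2\cos(2\pi n/r)$ on the vectors where $\gamma$ has color $n$. Let $T_k$ be the Chebyshev polynomial with $T_k(2\cos t)=2\cos kt$. The projector on the line $\C\vp^P_a$ is
\begin{equation}\label{proj}
E^P_a=\prod_{\gamma\in P}\ \frac1r\sum_{k=0}^{r-1}\cos\Big(\frac{4\pi ka_\gamma}r\Big)T_{2k}(T^\gamma_r).
\end{equation}
The operator $E^P_aE^{P'}_b$ has rank at most one, and
\begin{equation}\label{trEE}
|\Tr(E^P_aE^{P'}_b)|=|\la\vp^P_a,\vp^{P'}_b\ra|^2.
\end{equation}

\subsection{The volume of a pair of decompositions}\label{volumes}

Cut $\Sigma$ along the curves common to $P$ and $P'$, and discard the components which are pairs of pants. For each remaining open subsurface $S$, remove from $S\times[0,1]$ the curves of $P\times\{0\}$ and $P'\times\{1\}$. By Thurston's hyperbolization theorem, the result has a complete hyperbolic metric of finite volume whose boundary consists of geodesic thrice punctured spheres. We call it a \emph{block}, and we define $V(P,P')$ as the sum of the volumes of the blocks. Their doubles are the hyperbolic pieces of $M(P,P')$, so
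\begin{equation}\label{double}
\Vol(M(P,P'))=2V(P,P').
\end{equation}

\subsection{Pairings as traces of monodromies}

Let $\overline\Sigma$ be $\Sigma$ with its punctures filled. Then $M(P,P')$ is the complement of a link in $\overline\Sigma\times\R/\Z$. Write $RT_r(\mathbf c)$ for the TQFT invariant of this link colored by $\mathbf c$.

\begin{lemma}\label{tv}
The numbers $K_r(P,P')^4$, $\max_{\mathbf c}|RT_r(\mathbf c)|^2$ and $TV_r(M(P,P'))$ agree up to factors $r^{O(1)}$.
\end{lemma}
\begin{proof}
Up to a constant factor, $TV_r=\sum_{\mathbf c}|RT_r(\mathbf c)|^2$, see \cite{dky,bdky}. The number $RT_r(\mathbf c)$ is the trace of the product of the colored curve operators. A curve colored by $m$ has eigenvalue $S_{mn}/S_{1n}$ on the color $n$, where $S_{mn}=\frac2{\sqrt r}\sin(2\pi mn/r)$. The matrix $S$ is orthogonal and $r^{-2}\le|S_{1n}|\le1$. So the families $RT_r(\mathbf c)$ and $\Tr(E^P_aE^{P'}_b)$ are related by a linear map which is polynomially bounded, as is its inverse. We conclude by \eqref{trEE}.
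\end{proof}

\begin{lemma}\label{fiber}
In case {\rm(a)}, there is a fibration of $\Sigma\times\R/\Z$ over the circle whose fibers are transverse to the link $P\times\{0\}\cup P'\times\{\frac12\}$.
\end{lemma}
\begin{proof}
The curves are non-zero in homology, so some class in $H^1(\Sigma,\Z)$ vanishes on none of them. Represent it by a smooth loop of maps $u_t:\Sigma\to\R/\Z$ such that $u_0$ restricts to a covering on each curve of $P$, and $u_{1/2}$ on each curve of $P'$. For a large integer $n$, the map $(x,t)\mapsto u_t(x)+nt$ is a submersion, and so is its restriction to the link.
\end{proof}

We may take the fiber connected. It has genus at least $2$ and is punctured by the link, and $M(P,P')$ is the mapping torus of a mapping class $f$ of this punctured surface. By the TQFT axioms, $|RT_r(\mathbf c)|=|\Tr\rho_r(f)|$, with the punctures colored according to $\mathbf c$.

\section{A recursion in the level}\label{level}

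\subsection{The quantum dilogarithm}

For $\omega_1,\omega_2>0$ and $0<\re w<\omega_1+\omega_2$, Faddeev's function \cite{fad} is
\[
\Phi(w|\omega_1,\omega_2)=\exp\Big(-\int_{\R+i0}\frac{e^{wt}}{(e^{\omega_1t}-1)(e^{\omega_2t}-1)}\frac{dt}t\Big).
\]
It is symmetric in $\omega_1,\omega_2$ and homogeneous of degree $0$. It extends meromorphically by the relation $\Phi(w+\omega_1)=(1-e^{2\pi iw/\omega_2})\Phi(w)$. Its zeros are the points $a\omega_1+b\omega_2$ with integers $a,b\ge1$, and its poles are those with $a,b\le0$. We put
\[
\Phi_r(w)=\Phi(w|1,1/\hbar),\qquad R_\hbar(x)=\Phi(x+1|1,1+\hbar)^{-1}.
\]
Then
\begin{equation}\label{fe}
\Phi_r(w+1)=(1-\zeta^w)\Phi_r(w),\qquad\Phi_r(w+r)=(1-e^{4\pi iw})\Phi_r(w).
\end{equation}
These relations and the integral give $\log|\Phi_r(w+n)|=O(r)$ for integers $n=O(r)$ in two situations: when $w\notin\frac12\Z$ is fixed, and when $\hbar w$ stays in a compact subset of the upper half plane.

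Passing from $r$ to $r+2$ adds $1$ to $1/\hbar$. Apply the identity
\[
\frac1{(a-1)(b-1)}-\frac1{(a-1)(ab-1)}=\frac b{(b-1)(ab-1)}
\]
under the integral, with $a=e^t$ and $b=e^{t/\hbar}$. This gives the case $k=0$ of
\begin{equation}\label{three}
\Phi_{r+2}(w+k)=R_\hbar(\hbar w-k)\,\Phi_r(w),\qquad k\in\Z,
\end{equation}
and the functional equations give the other cases.

For $\im x>0$ and $z=e^{2\pi ix}$, the residue formula yields $\log R_0(x)=-\frac1{2\pi i}\mathrm{Li}_2(z)-x\log(1-z)$. Let $D(z)=\im\mathrm{Li}_2(z)+\arg(1-z)\log|z|$ be the signed volume of the ideal tetrahedron of cross-ratio $z$. By real analytic continuation, for all $x\notin\Z$,
\begin{equation}\label{modR}
\log|R_0(x)|=-\frac{D(z)}{2\pi}-\re x\,\log|1-z|.
\end{equation}

\subsection{From level $r$ to level $r+2$}

Fix a symmetric integer matrix $B$ of size $d$, and $\ep\in\{0,\pm1\}^d$. Let $\nu,w\in\C^d$ satisfy $w_j\notin\frac12\Z$ when $\ep_j\neq0$, and
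\[
(-1)^{B_{jj}}e^{4\pi i\nu_j}(1-e^{4\pi iw_j})^{\ep_j}=1\qquad\text{for all }j.
\]
These conditions do not involve $r$ and are invariant under integer shifts. They make
\[
f_r(n)=(-q)^{n\cdot Bn}\,\zeta^{\nu\cdot n}\prod_j\Phi_r(w_j+n_j)^{\ep_j}
\]
an $r$-periodic function on $\Z^d$. We call $S_r(\nu,w)=\sum_{n\in(\Z/r)^d}f_r(n)$ a \emph{dilogarithmic sum}.

Inserting $\zeta^{m\cdot n}$ in the sum replaces $\nu$ by $\nu+m$. We denote this operation by $y^m$. Invariance of the sum under $n_j\mapsto n_j+1$ gives linear relations between the insertions. When $\hbar\to0$ and $\hbar(\nu,w)\to(\alpha,\theta)$, these relations tend to the monomial multiples of the \emph{critical equations}, with denominators cleared:
\begin{equation}\label{crit}
(-1)^{B_{jj}}e^{2\pi i\alpha_j}(1-z_j)^{\ep_j}\prod_ky_k^{B_{jk}}=1,\qquad z_j=e^{2\pi i\theta_j}y_j.
\end{equation}

\begin{proposition}\label{shift}
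There are continuous functions $c_m$ on $[0,1]\times\C^{2d}$, indexed by $m\in\Z^d$ and satisfying $|c_m|\le Ce^{-|m|^2/C}$ on each compact set, such that
\begin{equation}\label{rec}
S_{r+2}(\nu,w)=\sum_mc_m(\hbar,\hbar\nu,\hbar w)\,S_r(\nu+m,w).
\end{equation}
Put $\Theta(y)=\sum_mc_m(0,\alpha,\theta)y^m$. If $\alpha$ is real and $y\in(\C^*)^d$ solves \eqref{crit}, then
\begin{equation}\label{modT}
\log|\Theta(y)|=-\sum_j\Big(\frac{\ep_j}{2\pi}D(z_j)+\alpha_j\log|y_j|+\ep_j\re\theta_j\log|1-z_j|\Big).
\end{equation}
\end{proposition}
\begin{proof}
Define
\[
G(x)=\exp\Big(-\frac{i\pi}{1+\hbar}(x\cdot Bx+2\alpha\cdot x)\Big)\prod_jR_\hbar(x_j+\theta_j)^{\ep_j}.
\]
Take $(\alpha,\theta)=\hbar(\nu,w)$. Write $\hbar'=\hbar/(1+\hbar)$ and $B[n]=n\cdot Bn$. One has
\[
\hbar'B[n+k]=\hbar B[n]-\frac{B[\hbar n-k]}{1+\hbar}+B[k],\qquad \hbar'(n+k)=\hbar n-\hbar'(\hbar n-k).
\]
Together with \eqref{three}, this gives $f_{r+2}(n+k)=G(\hbar n-k)f_r(n)$ for all $n,k\in\Z^d$.

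Lemma \ref{unity} provides entire functions $\chi_{\pm1}$, and we set $\chi_0=\chi_1$. The function $\chi(x)=\prod_j\chi_{\ep_j}(x_j+\theta_j)$ satisfies $\sum_{n\in\Z^d}\chi(x+(1+\hbar)n)=1$. Moreover $\chi G$ is entire and bounded by $C\exp(-\frac12|\re x|^2+C|\im x|^2)$. Now sum
\[
f_{r+2}(n')\,\chi((1+\hbar)n-n')
\]
over the pairs $(n,n')\in\Z^{2d}$ modulo the translations by $(rl,(r+2)l)$, $l\in\Z^d$. Summing first over $n$ gives $S_{r+2}$. Summing first over $k=n'-n$ gives
\[
\sum_{n\in(\Z/r)^d}f_r(n)\sum_{k\in\Z^d}(\chi G)(\hbar n-k).
\]
Expand the periodic function $\sum_k(\chi G)(x-k)$ as $\sum c_me^{2\pi im\cdot x}$. This proves \eqref{rec}, and a shift of contour gives the Gaussian bound on $c_m$.

Let $\hbar=0$ and $y=e^{2\pi ix}$. The equations \eqref{crit} say exactly that $G(x-k)=G(x)$ for all $k\in\Z^d$. Hence $\Theta(y)=G(x)$. Their moduli give $\ep_j\log|1-z_j|=2\pi(B\im x)_j$. With \eqref{modR}, the terms containing $\re x$ cancel in $\log|G(x)|$, which leaves \eqref{modT}.
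\end{proof}

\section{Growth of mapping class group representations}\label{growth}

Proposition \ref{shift} suggests that a dilogarithmic sum grows at most at the rate given by the volume of a critical point. For this to be true, the insertions $y^m$ must stay bounded relative to the sum, which means that degenerate tetrahedra do not contribute. We show that this can be arranged for products of mutations.

\subsection{Mutations at a root of unity}\label{mut}

We follow the conventions of \cite{fg}. Let $\Lambda=\Z^I$ carry an integral skew form $\la\cdot,\cdot\ra$. Choose an integral bilinear form $b$ with $b(k,l)-b(l,k)=\la k,l\ra$ and $b(e,e)=1$ on the standard basis. The quantum torus $\mathcal T$ has a basis $(U^k)_{k\in\Lambda}$ with $U^kU^l=q^{2b(k,l)}U^{k+l}$. Put $X^k=q^{b(k,k)}U^k$. The mutation along $e\in\Lambda$ is the birational automorphism
\[
\mu_e(U^k)=U^k\prod_{i=0}^{\la e,k\ra-1}(1+q^{2i+1}X^e),
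\]
where $\prod_{i=0}^{n-1}$ means the inverse of $\prod_{i=n}^{-1}$ when $n<0$.

Mutating a basis of $\Lambda$ at its element $e$ replaces $e$ by $-e$ and every other element $e'$ by $e'+\max(0,\la e',e\ra)e$. This keeps $b(e',e')$ odd. A \emph{word} is the list $e_1,\dots,e_L$ of the vectors at which one mutates successively, starting from the standard basis. We set $\mu=\mu_{e_1}\circ\dots\circ\mu_{e_L}$. An element is \emph{regular} if it stays a Laurent polynomial when $\mu_{e_L},\dots,\mu_{e_1}$ are applied in turn.

A \emph{trajectory} of the word is a sequence of characters $X_0,\dots,X_L:\Lambda\to\C^*$ with
\begin{equation}\label{traj}
z_j:=-X_{j-1}(e_j)\ne1,\qquad X_j(k)=X_{j-1}(k)(1-z_j)^{\la e_j,k\ra}.
\end{equation}
The \emph{volume} of the word is $W=\sup|\sum_jD(z_j)|$, taken over all trajectories.

We now build the usual cyclic intertwiners, compare \cite{bl}. Let $\mathcal R$ be the quotient of $\mathcal T$ by the relations $U^{rk}=1$. Both algebras carry the $\ell^1$ norm $\|\cdot\|$ of the coefficients. For $s\in\mathrm{Hom}(\Lambda,\C)$ define $\pi_s:\mathcal T\to\mathcal R$ by $\pi_s(U^k)=\zeta^{s(k)}U^k$. For $w\notin\frac12\Z$ put
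\[
\nu(w)=-\frac1{4\pi i}\log(1-e^{4\pi iw}),\qquad\psi(w;\zeta^n)=\zeta^{\nu(w)n}\Phi_r(w+n),
\]
with the principal logarithm. By \eqref{fe}, $\psi(w;\cdot)$ is a function on the $r$-th roots of unity, and
\begin{equation}\label{psi}
\psi(w+1;Y)=(1-\zeta^wY)\psi(w;Y)=\zeta^{-\nu(w)}\psi(w;\zeta Y).
\end{equation}
The elements $Y_j=-\zeta^{-1/4}X^{e_j}$ of $\mathcal R$ satisfy $Y_j^r=1$. Starting from $s_0=s$, define
\[
w_j=s_{j-1}(e_j)+\tfrac34,\qquad s_j=s_{j-1}-\nu(w_j)\la e_j,\cdot\ra.
\]
These data do not depend on $r$. We say that $s$ is \emph{generic} if no $w_j$ lies in $\frac12\Z$. This is a non-empty Zariski open condition on $e^{4\pi is}$. By \eqref{psi}, conjugation by $\psi(w_j;Y_j)$ carries $\pi_{s_j}$ to $\pi_{s_{j-1}}\circ\mu_{e_j}$. So for regular $x$,
\begin{equation}\label{conj}
\pi_s(\mu(x))=g\,\pi_{s_L}(x)\,g^{-1},\qquad g=\psi(w_1;Y_1)\cdots\psi(w_L;Y_L).
\end{equation}

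From now on $C_I$ denotes constants which depend only on the cardinality of $I$. All other constants may depend on the word and on $s$.

\begin{theorem}\label{word}
For every word and every generic $s$,
\[
\limsup_{r\to\infty}\frac{4\pi}r\log\|g^{\pm1}\|\le W+C_I.
\]
\end{theorem}

The proof occupies the next three subsections.

\subsection{Difference equations}

Adjoin to $\mathcal T$ commuting elements $H^u$, $u\in\Lambda^*$, with $H^uU^k=\zeta^{u(k)}U^kH^u$. Extend the mutations by setting $\la e,u\ra=-u(e)$. Let $(u_i)_{i\in I}$ be dual to the last basis of the word. The $H^{u_i}$ are then the cluster variables of the last seed of a quantum cluster algebra with principal coefficients. By the quantum Laurent phenomenon \cite{bz}, a cluster variable is a Laurent polynomial in every seed, so they are regular. In particular $\mu(H^{u_i})=F_iH^{u_i}$, where $F_i\in\mathcal T$ has coefficients in $\Z[q^{\pm1}]$ independent of $r$.

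Let $H^u$ act on $\mathcal R$ as the automorphism $U^k\mapsto\zeta^{u(k)}U^k$. The computation leading to \eqref{conj} gives $F_{i,r}H^{u_i}(g)=g$, where $F_{i,r}=\zeta^{O(1)}\pi_s(F_i)$. Hence also $H^{u_i}(g^{-1})=g^{-1}F_{i,r}$.

To treat $g^{-1}$ we pass to the opposite algebra, which transposes $b$. Both cases then take the following form, with $\ep=\pm1$. For $k\in\Z^L$ let
\[
g_k=\psi(w_1+\ep k_1;Y_1)^\ep\cdots\psi(w_L+\ep k_L;Y_L)^\ep.
\]
We must bound $g_0$. It satisfies $\delta_i(g_0)=0$, where
\[
\delta_i(h)=F_{i,r}H^{u_i}(h)-h\quad\text{if }\ep=1,\qquad\delta_i(h)=H^{u_i}(h)-F_{i,r}h\quad\text{if }\ep=-1.
\]
In terms of the new skew form, the exponent in \eqref{traj} reads $\ep\la e_j,k\ra$. By \eqref{psi},
\begin{equation}\label{scale}
H^u(g_k)=\zeta^{O(|u|)}g_{k+\ep(u(e_j))_j}.
\end{equation}
Integer vectors are measured with the $\ell^1$ norm.

\begin{lemma}\label{cone}
There is $\kappa\in\Z^L$ such that $g_{k+\kappa+l}=\Pi_{k,l}\,g_k$ for all $k,l\in\Z^L$ with $|l|\le1$. Here $\Pi_{k,l}$ is a combination of a fixed finite set of monomials $U^e$, whose coefficients are bounded continuous functions of $(\hbar,\hbar k)$. For $l=0$, the limit $\Pi$ of $\Pi_{k,0}$ as $(\hbar,\hbar k)\to0$ is not zero.
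\end{lemma}
\begin{proof}
Raising $k_j$ by one multiplies the $j$-th factor by a binomial in $Y_j$. Moving $U^e$ from the right to the left of this factor shifts $k_j$ by $\pm\la e_j,e\ra$, up to a scalar $\zeta^{O(1)}$. So a Laurent polynomial can be moved across the factor without creating denominators, provided $k_j$ has been raised enough. Choose $\kappa_L,\kappa_{L-1},\dots,\kappa_1$ in this order, each large in terms of the previous ones. In the limit, each step is a birational substitution followed by multiplication by a power of a binomial. Therefore $\Pi\ne0$.
\end{proof}

\subsection{A weighted norm}

For $h=\sum h_kU^k\in\mathcal R$, $a\in\Z^I$ and $v\in\C^I$ with $\im v_i>0$, set
\[
Z_h(a,v)=\sum_{n\in(\Z/r)^I}\Big(\sum_kh_k\zeta^{k\cdot n}\Big)\zeta^{a\cdot n}\prod_i\psi(v_i;\zeta^{n_i}).
\]
This is holomorphic in $v$. Let $y_i$ and $\tau_i$ be the unit shifts of $a_i$ and $v_i$. A change of summation variable and \eqref{psi} give
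\begin{equation}\label{ops}
\tau_iZ_h=(1-\zeta^{v_i}y_i)Z_h,\quad Z_{H^u(h)}=\zeta^{-(a+\nu(v))\cdot u}\tau^{-u}Z_h,\quad Z_{U^kh}=y^kZ_{H^{b(k,\cdot)}(h)}.
\end{equation}
Let $\Omega=([-1,3]+i[\frac12,\frac32])^I$ and $\Omega_0=([0,2]+i)^I$. Given a closed ball $\mathcal A\subset\R^I$ and a smooth function $\Psi(\alpha,\theta)$ on $\mathcal A\times\Omega$, put
\[
\|h\|_\Psi=\max_{\hbar(a,v)\in\mathcal A\times\Omega}e^{\Psi(\hbar a,\hbar v)/\hbar}\,|Z_h(a,v)|.
\]

\begin{lemma}\label{norm}
One can choose $\mathcal A$ and $\Psi$, with $\Psi\le1$ and $|\nabla_\theta\Psi|\le C_I$, so that the following holds for $r$ large and all $h\ne0$.
\begin{enumerate}
\item $\|h\|\le e^{C_Ir}\|h\|_\Psi$.
\item The maximum is attained only when $\hbar(a,v)$ lies in a fixed compact subset $\mathcal K$ of the interior of $\mathcal A\times\Omega$.
\item For fixed $k$ and $u$, the maps $h\mapsto U^kh$ and $H^u$ are bounded for $\|\cdot\|_\Psi$, uniformly in $r$.
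\item $\|h\|_\Psi\le C_1\big(\|\Pi h\|_\Psi+\sum_i\|\delta_i(h)\|_\Psi\big)$ for a constant $C_1\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is a constant $C_0=C_I$ such that for every $a$,
\begin{equation}\label{span}
\max_{\hbar v\in\Omega}|Z_h(a,v)|\le e^{C_0/\hbar}\|h\|,\qquad\max_{\hbar v\in\Omega_0}|Z_h(a,v)|\ge e^{-C_0/\hbar}\|h\|.
\end{equation}
The first bound follows from $\log|\psi|=O(r)$. For the second, take $v$ with all coordinates $i/\hbar$. Fourier inversion gives such a lower bound for $Z_h(a',v)$ at some $a'\in a+[0,r)^I$. At most $|I|r$ applications of the first identity in \eqref{ops} express $Z_h(a',v)$ through values $Z_h(a,v')$ with $\hbar v'\in\Omega_0$, and each application costs a factor at most $2e^{2\pi}$.

Now regard $y,\tau,\mathsf a=e^{2\pi i\alpha}$ and $\mathsf x=e^{2\pi i\theta}$ as commuting invertible variables. Following \eqref{ops}, put $H^u=(\mathsf a\tau)^{-u}$ and $U^k=y^kH^{b(k,\cdot)}$. Consider, at $q=1$, the system
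\[
\tau_i=1-\mathsf x_iy_i,\qquad F_i(U)^\ep H^{u_i}=1,\qquad\Pi(U)=0.
\]
A solution is determined by $(U,\mathsf a)$, and $U$ lies on a hypersurface. So the solution set has dimension less than $2|I|$. By the Nullstellensatz, the ideal of the system contains a non-zero polynomial $\Xi(\mathsf a,\mathsf x)$. Choose $\alpha_0\in\R^I$ such that $\Xi(e^{2\pi i\alpha_0},e^{2\pi i\theta})$ is not identically zero in $\theta$. Its zero set $\mathcal H\subset\Omega$ is compact and has measure zero.

Fix a smooth $\Psi_0\le0$ on $\Omega$, depending only on $|I|$, equal to $0$ on $\Omega_0$ and to $-2C_0-4$ near $\partial\Omega$. Take a smooth function with values in $[0,1+\sup|\Delta\Psi_0|]$, maximal near $\mathcal H$, whose support has very small measure. Its Newtonian potential $\Psi_1$ has $C^1$ norm less than $1$ on $\Omega$, and $\Delta(\Psi_0+\Psi_1)>0$ near $\mathcal H$. Let $\mathcal A$ be the unit ball centered at $\alpha_0$, and set
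\[
\Psi=\Psi_0(\theta)+\Psi_1(\theta)-C|\alpha-\alpha_0|^2,\qquad\mathcal K=\{\Psi\ge-2C_0-2,\ \Delta_\theta\Psi\le0\}.
\]
For $C$ large, $\mathcal K$ lies in the interior of $\mathcal A\times\Omega$ and $\Xi$ does not vanish on $\mathcal K$.

Point 1 follows from \eqref{span}, with $\hbar a$ as close as possible to $\alpha_0$. The same bounds show that $\Psi\ge-2C_0-2$ at a maximum, which is therefore interior. Near it $\log|Z_h|$ is pluriharmonic in $v$, so $\Delta_\theta\Psi\le0$ there. This proves 2. A bounded shift of $(a,v)$ changes the weight by a bounded factor, so 2 and \eqref{ops} give 3.

For 4, write $\Xi$ as a combination of the equations of the system. Freeze $\mathsf a,\mathsf x$ at a point where the maximum for $h$ is attained, read $y,\tau$ as shifts, and apply this identity to $Z_h$ at that point. By \eqref{ops},
\[
\min_{\mathcal K}|\Xi|\cdot\|h\|_\Psi\le C\Big(\|\Pi h\|_\Psi+\sum_i\|\delta_i(h)\|_\Psi\Big)+O(\hbar)\|h\|_\Psi.\qedhere
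\]
\end{proof}

By Lemmas \ref{cone} and \ref{norm}, there is $C_2\ge1$ with $\|g_{n\kappa+l}\|_\Psi\le C_2^n\|g_0\|_\Psi$ whenever $|l|\le n$. Put $\beta=2C_1$ and $R=(\beta C_2)^2$. For an integer $N$ define
\[
\mathcal N_r=\max_{|l|\le n\le N}\ \beta^nR^{-|l|}\|g_{n\kappa+l}\|_\Psi.
\]
The next lemma is what excludes degenerate tetrahedra.

\begin{lemma}\label{deep}
If $r$ is large and $N\le r^{3/4}$, every maximizing pair $(n,l)$ has $n=N$ and $|l|\le N/2$.
\end{lemma}
\begin{proof}
Comparison with the pair $(0,0)$ gives $(\beta C_2)^nR^{-|l|}\ge1$, hence $|l|\le n/2$. Put $k=n\kappa+l$, so that $\hbar k\to0$. We claim that $\|\delta_i(g_k)\|_\Psi=o(\|g_k\|_\Psi)$. Fix $n_0$ larger than all the numbers $\sum_j|u_i(e_j)|$.

Suppose $n<2n_0$. Then $g_k=\Pi'g_0$, where $\Pi'$ has bounded degree and bounded coefficients. It commutes with $\delta_i$ up to $O(\hbar)$. Since $\delta_i(g_0)=0$ and $\|g_0\|_\Psi\le\beta^{2n_0}\|g_k\|_\Psi$, the claim holds.

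Suppose $n\ge2n_0$. By \eqref{scale} and Lemma \ref{cone}, for every $k\in\Z^L$ we have $\delta_i(g_k)=\Pi''g_{k-n_0\kappa}$, where $\Pi''$ has bounded degree and coefficients continuous in $(\hbar,\hbar k)$. For $k=0$ and $r$ large these coefficients vanish, because $\delta_i(g_0)=0$ and $g_{-n_0\kappa}$ is invertible. So they tend to $0$ with $(\hbar,\hbar k)$. Maximality gives $\|g_{k-n_0\kappa}\|_\Psi\le\beta^{n_0}\|g_k\|_\Psi$, and the claim follows.

If $n<N$, maximality also gives $\|g_{k+\kappa}\|_\Psi\le\beta^{-1}\|g_k\|_\Psi$. Point 4 of Lemma \ref{norm}, applied to $g_k$, then yields $1\le\frac12+o(1)$, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{word}}

Expand each factor of $g_k$ in powers of $Y_j$ by the finite Fourier transform. We find that $r^LZ_{g_k}(a,v)$ is the sum, over $p,m\in(\Z/r)^L$ and $n\in(\Z/r)^I$, of
\begin{multline*}
\zeta^{a\cdot n}\prod_{i\in I}\psi(v_i;\zeta^{n_i})\prod_{j<j'}\zeta^{b(e_j,e_{j'})m_jm_{j'}}\\
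\times\prod_j\psi(w_j+\ep k_j;\zeta^{p_j})^\ep\,\zeta^{m_j(e_j\cdot n-p_j-1/4)}(-q)^{b(e_j,e_j)m_j^2}.
\end{multline*}
For fixed $(k,a,v)$ this is a dilogarithmic sum whose parameters do not depend on $r$. If $\hbar k\to0$ and $\hbar(a,v)\to(\alpha,\theta)$, all its other rescaled parameters tend to $0$.

\emph{Critical points.} Denote by $z_j,\eta_j,y_i$ the insertions of $\zeta^{p_j},\zeta^{m_j},\zeta^{n_i}$. At a solution of \eqref{crit} put
\[
X_j(e)=y^e\prod_{j'\le j}\eta_{j'}^{b(e_{j'},e)}\prod_{j'>j}\eta_{j'}^{b(e,e_{j'})}.
\]
The equation for $p_j$ is $\eta_j=(1-z_j)^\ep$, and the equation for $m_j$ is $z_j=-X_{j-1}(e_j)$. So $(X_j)$ is a trajectory. With $\tau_i=1-e^{2\pi i\theta_i}y_i$, formula \eqref{modT} gives
\begin{equation}\label{thetabound}
\log|\Theta|\le\frac{W+|I|v_3}{2\pi}-\alpha\cdot\log|y|-\re\theta\cdot\log|\tau|.
\end{equation}

\emph{A Banach algebra.} Inserting $\eta_j$ shifts $k_j$, by \eqref{psi}. Inserting $z_j$ multiplies the $j$-th factor of $g_k$ by $Y_j$, which we move to the left and absorb using \eqref{ops} and \eqref{scale}. Hence a monomial of degree $d$ in $(z^{\pm1},\eta^{\pm1})$ shifts $(k,a)$ by $O(d)$, up to a scalar of modulus $e^{O(\hbar d)}$.

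Fix $R_1$ large in terms of $R$, $\Psi$ and these constants. Over a point of $\mathcal K$, give to the product of such a monomial with $y^u\tau^{u'}$ the weight
\begin{equation}\label{weight}
R_1^d\exp(-u\cdot\nabla_\alpha\Psi-u'\cdot\nabla_{\re\theta}\Psi).
\end{equation}
After rescaling $y$ and $\tau$, this weight does not depend on the point. Let $\mathcal B$ be the Banach algebra of continuous maps from $\mathcal K$ to Laurent series with the weighted $\ell^1$ norm, divided by the closed ideal generated by the critical equations and by $\tau_i-1+e^{2\pi i\theta_i}y_i$. A character of $\mathcal B$ is a point of $\mathcal K$ together with a critical point satisfying $\log|y|=-\nabla_\alpha\Psi$ and $\log|\tau|=-\nabla_{\re\theta}\Psi$. Consider the element
\[
\widetilde\Theta=\Theta\cdot\exp\big(\Psi-(\alpha,\theta)\cdot\nabla\Psi\big)\in\mathcal B.
\]
By \eqref{thetabound}, at every character we have
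\[
\log|\widetilde\Theta|\le\frac{W+|I|v_3}{2\pi}+\Psi-\im\theta\cdot\nabla_{\im\theta}\Psi\le\frac W{2\pi}+C_I.
\]
Put $\lambda=\frac W{2\pi}+C_I+1$. By the spectral radius formula there is an integer $J\ge1$ with $\|\widetilde\Theta^J\|_{\mathcal B}<e^{J\lambda}$.

\emph{The inequality between levels.} We claim that for $r$ large and $r^{2/3}\le N\le r^{3/4}$,
\begin{equation}\label{step}
\mathcal N_{r+2J}\le e^{J\lambda}\mathcal N_r,
\end{equation}
with the same $N$ on both sides. Suppose this fails along a sequence. Let $k=N\kappa+l$ and $(a,v)$ realize $\mathcal N_{r+2J}$, as in Lemma \ref{deep}. Passing to a subsequence, assume that $\hbar(a,v)$ converges to a point of $\mathcal K$. Set
\[
\mathcal M=\mathcal N_r\,\beta^{-N}R^{|l|}e^{-\Psi(\hbar a,\hbar v)/\hbar}.
\]
We have $\mathcal M\ge e^{-Cr}$, because $\mathcal N_r\ge\|g_0\|_\Psi$ and $\|g_0^{-1}\|\le e^{Cr}$.

Since $|l|\le N/2$, every shift of $k$ by at most $N/2$ competes in the maximum $\mathcal N_r$. So at level $r$, an insertion of degree $d\le N/C$ in $Z_{g_k}(a,v)$ is bounded by $C^d\mathcal M$. Along a further subsequence, all fixed insertions divided by $\mathcal M$ converge. The limits are bounded by \eqref{weight} and satisfy the relations of $\mathcal B$. They define a linear form $t$ of norm at most $1$ on $\mathcal B$.

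Apply \eqref{rec} $J$ times, keeping at each step the insertions of degree at most $N/CJ$. Every sum is bounded by $e^{Cr}$, so the error is at most $e^{Cr-N^2/C}=o(\mathcal M)$. By dominated convergence, the value of $Z_{g_k}(a,v)$ at level $r+2J$, divided by $\mathcal M$, tends to $t(\Theta^J)$. Adding $J$ to $1/\hbar$ multiplies the weight $e^{\Psi(\hbar a,\hbar v)/\hbar}$ by a factor which tends to $\exp J(\Psi-(\alpha,\theta)\cdot\nabla\Psi)$. Therefore
\[
\mathcal N_{r+2J}/\mathcal N_r\longrightarrow|t(\widetilde\Theta^J)|<e^{J\lambda},
\]
a contradiction.

Finally, given a large level $r_1$, take $N=\lceil r_1^{2/3}\rceil$ and iterate \eqref{step} down to a level $r$ close to $r_1^{9/10}$. There $\mathcal N_r\le e^{Cr}=e^{o(r_1)}$. So at level $r_1$ we get $\|g_0\|_\Psi\le\mathcal N_{r_1}\le e^{r_1(\lambda/2+o(1))}$, and point 1 of Lemma \ref{norm} finishes the proof.\qed

\subsection{Application to fibered manifolds}

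\begin{theorem}\label{upper}
Let $F$ be a surface of genus at least $2$ with at least one puncture, and let $f$ be a mapping class with mapping torus $M_f$. Uniformly in the colorings $c$ preserved by $f$, the spectral radius of $\rho_r(f)$ on $V_r(F,c)$ is at most $\exp\big(\frac r{4\pi}(\Vol(M_f)+o(1))\big)$.
\end{theorem}

Passing to a power, we may assume that $f$ fixes the punctures. Fix an ideal triangulation $\mathfrak t$ of $F$ without self-folded triangles. Let $I$ be its set of edges, with the usual skew form. Let $\mathcal S$ be the subalgebra of the Kauffman algebra of $F$ spanned by the multicurves which vanish in $H_1(F,\Z/2)$. We use the following known facts.
\begin{itemize}
\item[-] The quantum trace of Bonahon and Wong \cite{bw1} is an injective morphism $\tr:\mathcal S\to\mathcal T$. It is natural under homeomorphisms, and the quantum traces of two triangulations related by a flip correspond under the mutation along the flipped edge.
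\item[-] Two triangulations without self-folded triangles are joined by flips through such triangulations \cite{lab}.
\item[-] Let $\mathcal Z$ be the algebra $\mathcal S$ at $A=-1$. The map $\gamma\mapsto T_r(\gamma)$ sends $\mathcal Z$ into the center of $\mathcal S$. Composing with $\tr$ gives an embedding of $\mathcal Z$ in the ring of Laurent polynomials in the $U^{rk}$, which depends at most on $r$ modulo $4$ \cite{bw2}. Every element of $\mathcal S$ is integral over $\mathcal Z$ \cite{af}.
\item[-] The ring $\mathcal Z$ consists of the invariants of a finite group in the character ring of a free group \cite{ps}. So it is a normal affine domain of dimension $|I|$.
\end{itemize}

\begin{lemma}\label{dom}
There is $C$, independent of $r$ and $c$, with the following property. If $x\in\mathcal S$ and $\tr(x)$ has degree at most $n$, the eigenvalues of $x$ on $V_r(F,c)$ have modulus at most $C^{n/r}\|\tr(x)\|$.
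\end{lemma}
\begin{proof}
We have $T_r(T^\gamma_r)=-2$ for every simple curve $\gamma$. So $\mathcal Z$ acts on $V_r(F,c)$ through a point $o\in\mathrm{Spec}\,\mathcal Z$ independent of $r$ and $c$. The map from the torus of the variables $U^{rk}$ to $\mathrm{Spec}\,\mathcal Z$ is dominant and generically finite. It is therefore finite and free over a dense affine open set $O$, and so is the algebra $\mathcal T$.

Let $p$ be the characteristic polynomial, over $O$, of left multiplication by $\tr(x)$ on $\mathcal T$. Its coefficients are integral over $\mathcal Z$, hence belong to $\mathcal Z$. Since $\tr$ is injective, $p(x)=0$. So the eigenvalues of $x$ on $V_r(F,c)$ are roots of $p$ at $o$.

Fix a holomorphic disc in $\mathrm{Spec}\,\mathcal Z$ centered at $o$, with boundary in $O$. The largest modulus of a root of $p$ is subharmonic on this disc. The boundary has compact preimage in the torus, so on the boundary each root is an eigenvalue of some $\pi_s(\tr x)$ with $s$ in a fixed bounded set. Its modulus is at most $\|\pi_s(\tr x)\|\le C^{n/r}\|\tr(x)\|$.
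\end{proof}

Choose a sequence of flips from $\mathfrak t$ to $f(\mathfrak t)$ as above. Its translates join $\mathfrak t$ to $f^m(\mathfrak t)$. Let $W_m$ be the volume of the corresponding word.

\begin{lemma}\label{gromov}
$\limsup_{m\to\infty} W_m/m\le\Vol(M_f)$.
\end{lemma}
\begin{proof}
This is the straightening argument of Gromov and Thurston \cite{thu}. Let $\mathcal P$ be the set of lifts of the punctures to the universal cover of $F$. The group $\pi_1M_f$, generated by $\pi_1F$ and a lift $\sigma$ of $f$, acts on $\mathcal P$. Let $C_*$ be the complex of real alternating chains on $\mathcal P$, modulo $\pi_1F$.

Each flip gives an ideal tetrahedron. The tetrahedra of the first sequence of flips form a chain $c\in C_3$, and after truncation they form a relative fundamental cycle of $M_f$. Take another relative fundamental cycle, of $\ell^1$ norm at most $\|M_f\|+\varepsilon$. Send its vertices equivariantly to $\mathcal P$, each boundary vertex going to its cusp. This gives $c'\in C_3$, of no larger norm, with
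\[
c-c'=\partial e+(\sigma-1)e'
\]
for some finite chains $e\in C_4$ and $e'\in C_3$.

A trajectory is a system of complex shear coordinates. It defines a map $\mathcal P\to\C P^1$, equivariant under a representation of $\pi_1F$, and $z_j$ is the cross-ratio of the $j$-th tetrahedron. The signed volume of ideal tetrahedra pulls back to a cocycle on $C_3$ bounded by $v_3$. Evaluating it on $\sum_{i<m}\sigma^ic$ gives
\[
\Big|\sum_jD(z_j)\Big|\le mv_3(\|M_f\|+\varepsilon)+2v_3\|e'\|_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix a pants decomposition $P$ of $F$. By \eqref{proj}, $E^P_a$ is the action of some $x_a\in\mathcal S$ with $\|\tr(x_a)\|\le e^{C'r}$. In this proof $C'$ denotes constants independent of $m$.

Fix $m$. We have $\tr(f^mx_b)=\mu(x')$, where $x'$ is $\tr(x_b)$ written in the last basis of the word. The element $x'$ is regular and has the same norm as $\tr(x_b)$. Both $x'$ and $\mu(x')$ have degree $O(r)$. For fixed generic $s$ and $r$ large, \eqref{conj} and Theorem \ref{word} give
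\[
\|\pi_s(\tr f^mx_b)\|\le\exp\Big(\frac r{2\pi}(W_m+C')\Big).
\]
The coefficient of $U^k$ on the left is $\zeta^{s(k)}$ times a Laurent polynomial of bounded degree in $e^{4\pi is}$, whose coefficients are those of the $U^{k+rl}$ in $\tr(f^mx_b)$. Interpolation at finitely many generic $s$ gives the same bound for $\|\tr(f^mx_b)\|$.

Apply Lemma \ref{dom} to $x_a\cdot f^mx_b$ and use \eqref{trEE}. All entries of $\rho_r(f)^m$ in the basis of $P$ are then at most $\exp(\frac r{4\pi}(W_m+C'))$ for $r$ large. The dimension is polynomial in $r$, so the spectral radius of $\rho_r(f)$ is at most $\exp(\frac r{4\pi m}(W_m+C'+1))$. Let $m\to\infty$ and use Lemma \ref{gromov}.
\end{proof}

Combining Theorem \ref{upper} with \eqref{double} and Lemmas \ref{tv} and \ref{fiber}, we obtain:

\begin{corollary}\label{upperK}
In case {\rm(a)}, $\limsup\frac{4\pi}r\log K_r(P,P')\le V(P,P')$.
\end{corollary}

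\section{Asymptotics of pairings}\label{pairings}

Until Subsection \ref{appl}, $\Sigma$ is closed of genus $g\ge2$. Let $\T$ be its Teichm\"uller space. Let $\omega=\frac i2\sum g_{j\bar k}dz_j\wedge d\bar z_k$ be the Weil--Petersson form, for the Hermitian norm $\int|\mu|^2dA$ on harmonic Beltrami differentials. In Fenchel--Nielsen coordinates, $\omega=\frac12\sum d\ell\wedge d\tau$.

The completion $\widehat\T$ consists of marked nodal surfaces. A pants decomposition $P$ gives a point of $\widehat\T$, which we also call $P$. Let $\T_P$ be the set of surfaces whose nodes belong to $P$, divided by the Dehn twists along $P$. It is a connected complex manifold and an orbifold chart of $\Mg$, and the nodal surfaces form a divisor in it \cite{hk}. We abbreviate plurisubharmonic to psh.

\subsection{A Liouville property}

\begin{lemma}\label{liouville}
Let $w$ be psh and bounded above on $\T$. Let $O\subset\T$ be open and non-empty, let $Q$ be a pants decomposition, and let $\mathcal E$ be a finite set of curves. Then $\sup w$ is the supremum of $w$ on the sets $fO$, where $f$ runs over the mapping classes such that $fQ$ contains no curve of $\mathcal E$.
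\end{lemma}
\begin{proof}
The upper regularization of $\sup_fw\circ f$, taken over all mapping classes, is psh, bounded above and invariant. It descends to a finite manifold cover of the moduli space. This cover is quasi-projective, so the function is constant, equal to $\sup w$.

Thus there are $f_j$ such that the supremum of $w\circ f_j$ on a fixed compact ball tends to $\sup w$. By compactness of psh functions and the maximum principle, $w\circ f_j\to\sup w$ in $L^1_{\rm loc}$. Choose mapping classes $h_0,\dots,h_{|\mathcal E|}$ such that no two of the $h_iQ$ share a curve, for instance suitable powers of a pseudo-Anosov class. For some $i$ and infinitely many $j$, the decomposition $f_jh_iQ$ avoids $\mathcal E$. The supremum of $w$ on $f_jh_iO$ tends to $\sup w$.
\end{proof}

\subsection{Renormalized volume}

Let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $(X,Y)$, normalized by $V_R(X,X)=0$. It is symmetric, and invariant under the diagonal action of mapping classes. We use three known properties.
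\begin{itemize}
\item[-] It is Lipschitz for the Weil--Petersson metric \cite{sch}, so it extends to $\widehat\T\times\widehat\T$.
\item[-] For each $X$, one has $\ddb V_R(X,\cdot)=\frac12\omega$. This is the theorem of Takhtajan and Teo \cite{tt}, whose Liouville action is $-4V_R$ up to an additive constant. By uniform convergence it holds for $X\in\widehat\T$.
\item[-] If $V_C$ is the volume of the convex core and $\ell_\beta$ the length of its bending lamination, then $V_C-\frac12\ell_\beta\le V_R\le V_C$ \cite{bbb}.
\end{itemize}

\begin{proposition}\label{vrv}
For all pants decompositions, $V_R(P,P')=V(P,P')$.
\end{proposition}
\begin{proof}
Suppose first that there is no common curve. By Thurston's Dehn filling theorem \cite{thu}, for large $n$ the manifold $\Sigma\times\R/\Z$ is a hyperbolic orbifold with cone angle $2\pi/n$ along the link. As $n\to\infty$, its volume tends to $2V(P,P')$ and the singular curves become arbitrarily short. By Mostow rigidity the symmetry $t\mapsto-t$ is realized by an isometry. Each half is therefore convex, with boundary bent exactly along $P$ and $P'$, so it is the convex core of a quasi-Fuchsian manifold $(X_n,Y_n)$. We have $V_C\to V(P,P')$ and $\ell_\beta\to0$. By Sullivan's theorem \cite{epm}, the conformal boundary is uniformly bi-Lipschitz to the boundary of the core. Hence $X_n\to P$ and $Y_n\to P'$, which proves this case.

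In general, let $t$ be the product of the Dehn twists along $P'$. The functions
\[
\eta_k(Y)=V_R(P,t^kY)-V_R(P',t^kY)=V_R(P,t^kY)-V_R(P',Y)
\]
are pluriharmonic on $\T$, uniformly bounded and uniformly Lipschitz. A subsequence converges on $\widehat\T$ to a function $\eta$ with the same properties.

Let $Q$ share no curve with $P'$. Glue the blocks of $(P,P')$ to the block of $(P',Q)$ along the pants of $P'$. This gives a hyperbolic manifold with geodesic boundary, of volume $V(P,P')+V(P',Q)$. Its $1/k$ Dehn filling along the curves of $P'\setminus P$ is the block of $(P,t^kQ)$, and this pair has no common curve for large $k$. By the Dehn filling theorem and the first case, $\eta(Q)=V(P,P')$.

Apply Lemma \ref{liouville} to $\eta$ and $-\eta$, with $\mathcal E=P'$ and with $O$ the smooth part of an arbitrarily small ball around a fixed $Q$. We get $\eta\equiv V(P,P')$. Finally $\eta(P')=V_R(P,P')$.
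\end{proof}

\subsection{Conformal blocks}

The Virasoro vertex algebra of the $(2,r)$ minimal model is strongly rational, with central charge $c=1-3(r-2)^2/r$. Its simple modules are indexed by our colors $n$, with the same fusion rules, and have conformal weights \cite{wang}
\[
h_n=\frac{(r-2n)^2-(r-2)^2}{8r}.
\]
The smallest weight is $h=\frac{1-(r-2)^2}{8r}$. Note that
\begin{equation}\label{ceff}
h=-\frac r8+O(1),\qquad c-24h=1-\frac3r.
\end{equation}
We need the following results. Here $\lambda$ is the Hodge line bundle on $\Mg$ and $\delta$ is the boundary divisor.
\begin{itemize}
\item[-] The coinvariants form a vector bundle $\mathbb V$ on $\Mg$ with a projectively flat logarithmic connection, given by an action of the Atiyah algebra of $\lambda^{c/2}$. By the sewing theorem, near a node with smoothing parameter $t$ there is a basis of flat conformal blocks of the form $t^{h_n}$ times a holomorphic section of $\mathbb V^*$ \cite{dgt1,dgt2}.
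\item[-] These bundles define the Reshetikhin--Turaev modular functor of a modular category with the above fusion rules and with twists $e^{2\pi ih_n}$ \cite{dw}.
\item[-] The line bundle $\lambda^{12}(-\delta)$ has a continuous Hermitian metric on $\Mg$ with Chern form $\omega/\pi^2$ \cite{wol1,wol2}.
\end{itemize}

The category in the second statement is that of our TQFT. Indeed, its product with the semion category has the fusion rules of $\mathrm{SU}_2$ at level $r-2$. By the classification of Fr\"ohlich and Kerler, see \cite{em}, it is therefore the even part of a Temperley--Lieb category with some parameter $A'$. This even part depends only on $A'^4$, which is a primitive $r$-th root of unity. The twist of the color $3$ gives $A'^8=e^{2\pi ih_3}=A^8$, and since $r$ is odd, $A'^4=A^4$. So the projective monodromy of $\mathbb V$ is $\rho_r$. A different orientation convention would replace $\rho_r$ by its dual, which does not affect the moduli of the pairings.

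\begin{proposition}\label{blocks}
There are maps $k_r:\T\to V_r(\Sigma)$, not identically zero, and a smooth $(1,1)$-form $\omega_0$ on $\Mg$ independent of $r$, with the following properties.
\begin{enumerate}
\item $k_r(fY)=\rho_r(f)k_r(Y)$ up to a factor of modulus one.
\item For all $P$ and $a$, the function $u_{a,r}=\frac{4\pi}r\log|\la k_r,\vp^P_a\ra|$ is locally bounded above on $\T_P$. Unless it is identically $-\infty$, it satisfies on $\T$
\[
\ddb u_{a,r}\ge\frac{4|h|}r\,\omega-\frac1r\,\omega_0.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The class of the vacuum vector is a global holomorphic section of $\mathbb V$. It is not zero: at a maximally degenerate curve, its component with all colors equal to $1$ is a product of vacuum three-point functions. Over $\T$, the connection identifies $\mathbb V$ with $V_r(\Sigma)\otimes\lambda^{c/2}$.

On the smooth locus, write $\lambda^{c/2}=(\lambda^{12}(-\delta))^h\otimes\lambda^{c/2-12h}$. Give the first factor the metric quoted above, and the second a metric induced by a fixed smooth metric on $\lambda$ over $\Mg$. Let $k_r$ be the vacuum section expressed in a unit frame of $\lambda^{c/2}$.

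Point 1 holds up to a scalar whose modulus is a homomorphism from the mapping class group to $\R_{>0}$. This homomorphism is trivial, since the abelianization is finite. In particular $u_{a,r}$ is invariant under the twists along $P$.

Near a point of $\T_P$, let $t$ be the product of the smoothing parameters of the nodes, and let $\sigma$ be a holomorphic frame of $\lambda$. Then $t\sigma^{12}$ is a frame of $\lambda^{12}(-\delta)$. In the frame $\sigma^{c/2}$, the pairing of the vacuum section with $\vp^P_a$ is a multivalued holomorphic function $\mathcal F_a$, and
\[
|\la k_r,\vp^P_a\ra|=|\mathcal F_a|\,|t|^{-h}\,\|t\sigma^{12}\|^h\,\|\sigma\|^{c/2-12h}.
\]
Since $h_n\ge h$ for all $n$, this is locally bounded. The inequality follows from \eqref{ceff} and the identity $\ddb\log\|t\sigma^{12}\|=-\omega/\pi$.
\end{proof}

The essential point is that $4|h|/r\to\frac12$. The curvature of the vacuum section thus matches that of the renormalized volume.

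\subsection{General pairing}

We call a pants decomposition \emph{non-separating} if all its curves are.

\begin{theorem}\label{main}
For non-separating $P$ and $P'$,
\[
\lim_{r\to\infty}\frac{4\pi}r\log K_r(P,P')=V(P,P').
\]
Moreover the $k_r$ can be multiplied by constants so that $\frac{4\pi}r\log\|k_r\|_P\to V_R(P,\cdot)$ in $L^1_{\rm loc}(\T)$ for every non-separating $P$.
\end{theorem}
\begin{proof}
It is enough to compute all limits along an arbitrary non-principal ultrafilter on the odd integers. Let $\ell(P,P')$ be the limit of $\frac{4\pi}r\log K_r(P,P')$. It is finite and satisfies the triangle inequality, by \eqref{compare}. For non-separating decompositions, Corollary \ref{upperK} and Proposition \ref{vrv} give
\begin{equation}\label{key}
\ell(P,P')\le V_R(P,P').
\end{equation}

\emph{Step 1: limit functions.} Choose finitely many pants decompositions $P_i$ and relatively compact open sets $O_i\subset\T_{P_i}$ whose images cover $\Mg$. Normalize $k_r$ by $\max_i\sup_{O_i}\|k_r\|_{P_i}=1$.

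Let $P$ be any pants decomposition, and let $Y\in\T$ lie over a given compact subset of $\T_P$. For some $f$ and $i$, the point $f^{-1}Y$ lies over $O_i$, so $\|k_r(Y)\|_{fP_i}\le1$. Both $P$ and $fP_i$ have bounded length on $Y$. By the collar lemma their intersection number is bounded, so $fP_i$ belongs to a finite set up to twists along $P$. By \eqref{compare}, the functions $\frac{4\pi}r\log\|k_r\|_P$ are therefore locally uniformly bounded above on $\T_P$.

Subtract $\frac{8|h|}rV_R(P,\cdot)$ from them and add a local potential of $\omega_0/r$. By Proposition \ref{blocks} we get psh functions, which extend across the nodal divisor because they are bounded above. By compactness, $\frac{4\pi}r\log\|k_r\|_P$ either tends locally uniformly to $-\infty$, or has a limit $u_P$ in $L^1_{\rm loc}$ such that
\[
w_P=u_P-V_R(P,\cdot)\quad\text{is psh on }\T_P.
\]
The normalization excludes the first alternative for some $P_i$, and then \eqref{compare} excludes it for all $P$. On $\T$ we have
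\begin{equation}\label{uP}
u_{fP}(fY)=u_P(Y),\qquad u_P\le u_{P'}+\ell(P,P').
\end{equation}

\emph{Step 2: $w_P$ is bounded above.} From now on $P$ is non-separating. Write any point of $\T$ as $fY$, with $Y$ over some $O_i$. Then $Y$ is at bounded distance from $P$. By \eqref{uP}, \eqref{key} and the Lipschitz property,
\[
u_P(fY)\le\ell(P,fP_i)\le V_R(P,fP)+\ell(P,P_i)\le V_R(P,fY)+C.
\]

\emph{Step 3: $w_P$ is constant.} Let $\nu_P$ be the value of $w_P$ at the point $P\in\T_P$, and let $\nu'>\nu_P$ be real. For every $f$ and $Y$, the same three facts give
\[
w_P(fY)\le u_P(Y)+V_R(P,fP)-V_R(P,fY)\le w_P(Y)+C\,d_{WP}(P,Y).
\]
By upper semicontinuity, the right side is less than $\nu'$ when $Y$ is close to $P$. Lemma \ref{liouville} gives $w_P\le\nu'$ on $\T$, hence on $\T_P$. So $w_P$ attains its maximum at the interior point $P$ of the connected manifold $\T_P$. It is therefore constant:
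\[
u_P=V_R(P,\cdot)+\nu_P.
\]

\emph{Step 4: conclusion.} Let $Y\to P'$ in the inequality of \eqref{uP}. We get
\[
V_R(P,P')+\nu_P\le\nu_{P'}+\ell(P,P')\le\nu_{P'}+V_R(P,P').
\]
By symmetry $\nu_P=\nu_{P'}$, and both inequalities are equalities. This proves the first statement. For the second, rescale $k_r$ so that $\frac{4\pi}r\log\|k_r\|_P-V_R(P,\cdot)$ has mean zero on a fixed ball, for one fixed $P$. Then all the $\nu_P$ vanish, along every ultrafilter.
\end{proof}

We need a refinement in which one of the two colorings is prescribed. Keep the last normalization and fix an ultrafilter. A sequence $a=(a_r)$ of colorings of a non-separating $P$ is \emph{good} if $u_{a_r,r}\to V_R(P,\cdot)$.

\begin{proposition}\label{good}
Good sequences exist. If $a$ is good for $P$ and $P'$ is non-separating, there is a good sequence $b$ for $P'$ with
\[
\lim\frac{4\pi}r\log|\la\vp^P_{a_r},\vp^{P'}_{b_r}\ra|=V(P,P').
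\]
\end{proposition}
\begin{proof}
Choose $a_r$ to maximize the supremum of $u_{a,r}-V_R(P,\cdot)$ on a fixed compact ball. The limit of these functions is psh, and non-positive by Theorem \ref{main}. By Hartogs' lemma it takes the value $0$ on the ball, so it vanishes identically.

For the second statement, let $u$ be the limit of
\[
\max_b\Big(\frac{4\pi}r\log|\la\vp^P_{a_r},\vp^{P'}_b\ra|+u_{b,r}\Big).
\]
Expanding $\vp^P_{a_r}$ in the basis of $P'$ and using Theorem \ref{main}, we get
\[
V_R(P,\cdot)\le u\le V(P,P')+V_R(P',\cdot)\quad\text{on }\T.
\]
The two bounds agree at $P'$. So the psh function $u-V_R(P',\cdot)$ on $\T_{P'}$ attains its maximum $V(P,P')$ at $P'$, and it is constant. Select $b_r$ as in the first part. The sum of the two terms in the maximum then tends to $V(P,P')+V_R(P',\cdot)$. Their limits are at most $V(P,P')$ and $V_R(P',\cdot)$ respectively, so both bounds are attained.
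\end{proof}

\subsection{Application to link complements and polyhedra}\label{appl}

If $P$ and $P'$ differ only inside a subsurface $S$, their pairings vanish unless the colors of the common curves agree. In that case they coincide, up to a phase, with the pairings in $S$.

Given a trivalent tree, join its leaves by a cycle. We call the resulting trivalent graph the \emph{closure} of the tree. It has no separating edge, so it is dual to a non-separating pants decomposition of a closed surface.

\begin{corollary}\label{planar}
Results \ref{r1} and \ref{r2} hold in both cases {\rm(a)} and {\rm(b)}.
\end{corollary}
\begin{proof}
In case (b), close up the trees dual to $P$ and $P'$ with the same cycle. This does not change $V$. It does not change $K_r$ either. Indeed, if $n_0$ is the odd element of $\{\frac{r\pm1}2\}$, the triple $(n_0,n_0,n)$ is admissible for every color $n$, so every coloring extends over the cycle. Result \ref{r1} thus follows from Theorem \ref{main}. Result \ref{r2} follows from it by Lemma \ref{tv} and \eqref{double}.
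\end{proof}

\begin{theorem}\label{poly}
For every 3-connected planar trivalent graph $\Gamma$,
\[
\lim_{r\to\infty}\frac{2\pi}r\log\max_c|\la\Gamma,c\ra_r|=\Vol(\overline\Gamma).
\]
\end{theorem}
\begin{proof}
Suppose first that the triangulation dual to $\Gamma$ has no separating triangle. By Whitney's theorem \cite{whi} it has a Hamiltonian cycle. This cycle cuts $\Gamma$ into two planar trees $T,T'$ with the same leaves, as in the classical theory of $3nj$-symbols. They define two pants decompositions $P_T,P_{T'}$ of a punctured sphere.

By the norm formula of \cite{bhmv}, the pairings of the two bases are the numbers $\la\Gamma,c\ra_r$, up to square roots of quantum dimensions. These factors have modulus $r^{O(1)}$. The block of $(P_T,P_{T'})$ is the exterior of $\Gamma$ in $S^3$, with cusps along the meridians of the edges. The reflection in the plane of $\Gamma$ cuts it into two copies of $\overline\Gamma$. So $V(P_T,P_{T'})=2\Vol(\overline\Gamma)$, and Corollary \ref{planar} proves this case.

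A separating triangle exhibits $\Gamma$ as the connected sum of two smaller graphs along a vertex. Under this operation $|\la\cdot\ra_r|$ is multiplicative. The rectifications are glued along an ideal triangle, so their volumes add. Repeating, we write $\Gamma$ as a tree of pieces of the first kind. The upper bound follows. For the lower bound, we must color all the pieces so that each has its maximal growth rate, and the three colors agree at each gluing vertex. We work along an arbitrary ultrafilter.

Take the closure of a very large ball in the regular trivalent tree, with a good sequence of colorings of the corresponding pants decomposition. Root the tree of pieces. For the root piece $T\cup T'$, embed $T$ at the center of the ball, and replace $P_T$ by $P_{T'}$ in the corresponding subsurface. The new graph is again the closure of a tree, so the new decomposition is non-separating. Proposition \ref{good} gives it a good sequence of colorings for which the piece has maximal growth rate. Every vertex of the piece, with its three colors, is now a vertex of one of two decompositions carrying a good sequence.

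Consider a child piece attached at one of these vertices, and let $P$ be the decomposition containing that vertex. Of the two trees of the child, take the one containing its gluing vertex. Embed it in the graph dual to $P$ so that the two gluing vertices and their three edges match. Replace it by the other tree of the child and apply Proposition \ref{good} again. This colors the child with maximal growth rate, compatibly with its parent. Different children are treated independently, and we continue in the same way with their own children.

A replacement changes distances in the graph by at most the size of the piece. So all the required embeddings exist if the initial ball is large enough. We obtain a sequence of admissible colorings of $\Gamma$ with growth rate $\Vol(\overline\Gamma)$.
\end{proof}

\appendix
\section{An entire partition of unity}

\begin{lemma}\label{unity}
For $\ep=\pm1$ there is an entire function $\chi_\ep$, depending continuously on $\hbar\in[0,1]$, such that $\sum_{n\in\Z}\chi_\ep(t+(1+\hbar)n)=1$, the product $\chi_\ep R_\hbar^\ep$ is entire, and uniformly in $\hbar$
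\[
|\chi_\ep(t)|+|\chi_\ep(t)R_\hbar(t)^\ep|\le C\exp\big(-(\re t)^2+C(\im t)^2\big).
\]
\end{lemma}
\begin{proof}
Write $\beta=1+\hbar$ and $R=R_\hbar$. Let $E(t)=\prod(1-t^4/z^4)$, where $z=a+b\beta$ and $(a,b)\ne(0,0)$ runs over the pairs of non-negative integers. There are $O(|t|^2)$ such $z$ below $|t|$, so $|E(t)|\le Ce^{C|t|^2}$. The functions $R^{\pm1}E$ are entire.

The integral defining $\Phi$ gives $\log R=O(1+|t|^2)$ on the strip $|\re t|\le\frac12$. The functional equation then gives
\[
\big|\log|R(t)|\big|\le C(1+|t|^2)+C(1+|t|)\log^+(1/|\im t|).
\]
By the sub-mean inequality on small discs, $|R^{\pm1}E|\le Ce^{C|t|^2}$. The same bound holds for $R^{\pm1}$ at a fixed distance from its poles.

Let $\gamma$ be the union of the rays $e^{\pm i\pi/3}\R_+$, oriented upwards. Near $\gamma$ the function $|E|$ is bounded below, because $|E(u)|\ge1$ when $\re u^4\le0$. For a large constant $M$ and for $t$ to the right of $\gamma$, put
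\[
h(t)=\frac{E(t)e^{-Mt^2}}{2\pi i}\int_\gamma\frac{e^{Mu^2}}{E(u)}\,\frac{du}{t-u}.
\]
This extends to an entire function, given to the left of $\gamma$ by the same expression plus $1$. The integral is bounded on both sides, as one sees by moving the contour slightly. Also $Rh$ is entire, since the poles of $R$ lie in $[1,\infty)$.

Set $\chi_1(t)=h(t)-h(t+\beta)$. Its translates by $\beta\Z$ telescope to $1$. Since $R(t)=(1-e^{2\pi it})R(t+\beta)$, the product $\chi_1R$ is entire. The constant terms in $\chi_1$ cancel except between $\gamma-\beta$ and $\gamma$, where $|\re t|\le C+|\im t|$. The remaining terms of $\chi_1$ and $\chi_1R$ satisfy the required bound when $M$ is large.

Finally take $\chi_{-1}(t)=\chi_1(-t)$. The poles of $R^{-1}$ lie in $(-\infty,-1]$, and $R(t)^{-1}=(1-e^{2\pi i(t-\beta)})R(t-\beta)^{-1}$, so the same argument applies.
\end{proof}

\end{document}
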